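\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\LM}{\mathcal{LM}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Fuk}{\mathrm{Fuk}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

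\title[Finiteness of rigid special Lagrangians]{Localized mirror functors and finiteness of rigid special Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact Calabi-Yau threefold contains only finitely many embedded special Lagrangian rational homology spheres in each homology class, together with an analogue in every dimension. No genericity is assumed. This follows from a boundedness theorem for the Fukaya category of an arbitrary closed symplectic manifold: the Lagrangian branes of bounded volume all occur, as summands, in one analytic family over an affinoid base. The family is constructed with a localized mirror functor.
\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry relates Lagrangian submanifolds of a symplectic manifold $X$ to sheaves on a mirror space. In the formulation of Kontsevich \cite{Ko} they are objects of equivalent categories. In that of Strominger-Yau-Zaslow \cite{SYZ} the mirror is itself a moduli space of special Lagrangian tori. The moduli theory of sheaves begins with boundedness: semistable sheaves with fixed invariants are parametrized by a scheme of finite type, and so only finitely many of them are rigid. In this paper we prove symplectic counterparts of these two facts.

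The second one is a question in calibrated geometry. By McLean \cite{Mc}, a closed special Lagrangian $K$ is rigid exactly when $b_1(K)=0$. In a threefold this means that $K$ is a rational homology sphere. Joyce \cite{J1} proposed to count such spheres in a given homology class, with weight $|H_1(K;\Z)|$. The count presupposes that there are finitely many. They all have the same volume, so any sequence of them subconverges as currents. But the limit may be singular and have multiplicities, and then McLean's theorem does not apply to it. To our knowledge finiteness has remained open.

Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n$. By a \emph{brane} we mean a closed connected embedded spin Lagrangian with a flat $\C^\times$ connection and a weak bounding cochain. Floer cohomology is taken over the Novikov field $\Lambda$ and is $\Z/2$-graded in general. In the \emph{graded case} we are given a compatible almost complex structure and a nowhere vanishing $(n,0)$-form $\Omega$. Then branes are graded, bounding cochains have degree one, and Floer cohomology is $\Z$-graded. A Lagrangian is \emph{special} if $\Omega$ has constant phase on it. A non-zero brane $K$ is \emph{rigid} if $HF^1(K,K)=0$.

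\begin{theorem}\label{thm:slag}
In the graded case, for every $V$ there are only finitely many special Lagrangians of volume at most $V$ which underlie a rigid brane. This includes all closed connected embedded spin special Lagrangians with $b_1=b_2=0$. If $d\Omega=0$, there are finitely many in each homology class.

In particular, a compact Calabi-Yau threefold has only finitely many embedded special Lagrangian rational homology spheres in each homology class.
\end{theorem}

We do not analyze singular limits. Instead we use the Fukaya category. Cho-Hong-Lau \cite{CHL1} fix a reference Lagrangian torus $\bL$, regard its deformation space as a chart of the mirror, and transform a brane $K$ to the Floer complex $CF(\bL,K)$, which is a matrix factorization on this chart. In \cite{CHL2} the reference is a union of immersed Lagrangians and the chart is noncommutative. The feature that matters here is that the rank of the matrix factorization is the number of points of $\bL\cap K$. After a Hamiltonian perturbation this number is bounded in terms of $\vol(K)$. For a suitable reference we obtain the following.

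\begin{theorem}\label{thm:bounded}
Let $X$ be a closed symplectic manifold with a Riemannian metric. There is a finite collection $\bL$ of immersed Lagrangian spheres with the following property. For every $V$ there are an affinoid space $Z$ over $\Lambda$ and an analytic family $(P_z)_{z\in Z}$ of twisted complexes on $\bL$, such that every brane $K$ with $\vol(K)\le V$ satisfies, after a Hamiltonian isotopy and a shift,
$$K\oplus K[1]\cong P_z\qquad\text{for some } z\in Z.$$
This holds both in the $\Z/2$-graded and in the graded case.
\end{theorem}

Our twisted complexes include bounding cochains with matrix coefficients, see Section \ref{sec:tw}. The theorem assumes no bound on the curvature or the topology of $K$, or on the areas of its holomorphic discs. For instance, all branes on the smooth fibers of a special Lagrangian torus fibration of a Calabi-Yau manifold lie in one such family, whatever the singular fibers are.

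\begin{theorem}\label{thm:rigid}
For every $V$ there is a number $N(V)$ such that, among any $N(V)+1$ rigid branes of volume at most $V$, two are isomorphic up to shift.
\end{theorem}

Theorem \ref{thm:slag} follows from this and the uniqueness principle of Thomas-Yau \cite{TY}, which says that isomorphic special Lagrangian branes have the same support.

Finiteness properties of this kind are expected in the programs of Kontsevich-Soibelman \cite{KS} and Joyce \cite{J2}. When the Fukaya category is known to be smooth and proper, for instance through the generation criterion of \cite{Ab,AFOOO}, one can appeal to the moduli theory of To\"en-Vaqui\'e \cite{TV}. Our theorems have no such hypothesis.

The construction goes as follows. We first work modulo $T^\varepsilon$, where $\varepsilon>0$ depends only on $X$. At this energy the Floer theory of standard Lagrangians is local. We show that the diagonal of $X\times X$ is, up to an error $T^\delta$ with $\delta\ll\varepsilon$, a retract of a twisted complex of products of small Whitney spheres (Sections \ref{sec:low} and \ref{sec:ref}). These spheres form $\bL$. Hence every $K$ is approximated by a twisted complex whose size is linear in $\#(\bL\cap K)$. Since $\delta\ll\varepsilon$, Newton's method corrects the approximation to an isomorphism over $\Lambda$ of the same size (Section \ref{sec:lift}). Twisted complexes of bounded size form an affinoid space, and the Noetherian property gives finiteness (Section \ref{sec:bounded}).

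Several ideas come from earlier work. Resolutions of the diagonal are used by Nadler \cite{Na}, with triangulations, and by Abouzaid-Smith \cite{AS}, with quilts. Working at low energy and then lifting is the method of Tamarkin \cite{Ta}. Approximate generation with small error was proved by Ambrosioni-Biran-Cornea \cite{ABC} for cotangent bundles, $S^2$ and $T^2$, and by Guillermou-Viterbo-Zhang \cite{GVZ} for cotangent bundles. The passage from volume to intersection numbers is the Crofton inequality, in the form used by \c{C}ineli-Ginzburg-G\"urel \cite{CGG}.

Our Floer-theoretic input is quoted in Theorems \ref{thm:F1} and \ref{thm:F2}. It rests on the de Rham theory of Kuranishi structures. The number $N(V)$ is not effective, and we do not address wall-crossing for Joyce's count.

\section{Fukaya category and localized mirror functor}

\subsection{Preliminaries}
Let $\Lambda$ be the field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\C$, $\lambda_i\in\R$ and $\lambda_i\to\infty$. Let $\Lambda_0$ be its valuation ring and $\Lambda_+$ the maximal ideal. A structure is \emph{gapped} if its exponents lie in a discrete submonoid of $\R_{\ge0}$. We suppress Koszul signs and orientation local systems. Flat connections only insert holonomy factors, as in \cite{CHL1}, and are suppressed too.

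A grading of $K$ is a function $\theta$ such that $e^{-i\theta}\Omega|_K$ is a positive volume form. Suppose $T_pK=\R^n$ and $T_pK'=\bigoplus_j e^{i\phi_j}\R$ in a unitary frame, with $0<\phi_j<\pi$. Then $p\in CF(K,K')$ has degree
\begin{equation}\label{eq:deg}
\deg p=\frac1\pi\Big(\sum_j\phi_j+\theta(p)-\theta'(p)\Big).
\end{equation}
With the opposite convention, all angles below should be replaced by their negatives.

A \emph{clean collection} is a finite set of closed relatively spin immersed Lagrangians $\widetilde K\to X$, all of whose intersections and self-intersections are clean.

\begin{theorem}[\cite{FOOO,AJ}; {\cite[\S\S3, 14, 15]{Fu}}]\label{thm:F1}
Let $\bK$ be a clean collection in a closed symplectic manifold $X$, and fix a compatible almost complex structure.
\begin{enumerate}
\item There is a gapped, strictly unital, curved $A_\infty$-category over $\Lambda_0$ with objects $\bK$, in which $CF(K,K')$ is the completed de Rham complex of $\widetilde K\times_X\widetilde K'$. We have $\fm_k=\sum_ET^E\fm_{k,E}$ with $\fm_{1,0}=\pm d$. The other $\fm_{k,E}$ are defined by virtual integration over the moduli spaces of stable holomorphic polygons of area $E$.
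\item Up to gapped unital homotopy equivalence, the category is independent of choices and is compatible with passing to subcollections.
\item Hamiltonian diffeomorphisms transport weak bounding cochains. Floer cohomology over $\Lambda$ is invariant under Hamiltonian isotopy of either argument.
\end{enumerate}
\end{theorem}

We use the following standard features of the construction \cite{FOOO2}. The degree of an output is determined by the virtual dimension. A moduli space of dimension zero without boundary contributes its virtual count. For finitely many $(k,E)$ fixed in advance, the perturbations can be taken so small that the output is supported arbitrarily near the evaluation image of the moduli space.

By \cite[\S5.4]{FOOO} the category has a \emph{minimal model}, which has finite rank and satisfies $\fm_1\equiv0$ mod $\Lambda_+$. Homotopy equivalent minimal models are isomorphic. If $K$ bounds no non-constant stable polygon of area less than $\varepsilon$, then $\fm_0$ at $K$ vanishes modulo $T^\varepsilon$. So do the constant terms at $K$ of all these equivalences.

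\subsection{Twisted complexes and modules}\label{sec:tw}
Let $\cA$ be a minimal model for $\bK$. A \emph{twisted complex} $P$ of \emph{size} $s$ and \emph{curvature} $\lambda\in\Lambda_0$ consists of shifted objects $K_1[d_1],\dots,K_s[d_s]$ and an $s\times s$ matrix $b$ of morphisms of degree one. We require that the class $\bar b$ of $b$ modulo multiples of the units be strictly upper triangular modulo $\Lambda_+$, and that
$$\fm(e^b):=\sum_{k\ge0}\fm_k(b,\dots,b)=\lambda\cdot\one .$$
The sum converges, because the terms with $k\ge3$ depend only on $\bar b$. A brane is a twisted complex of size one, with $\lambda\in\Lambda_+$. In the graded case $\lambda=0$. Twisted complexes of curvature $\lambda$, with morphisms tensored with $\Lambda$, form the category $\Fuk_\lambda(\bK)$.

A \emph{module of curvature} $\lambda$ is a strictly unital left $A_\infty$-module $N$ over $\cA$, with $\fm_0$ replaced by $\fm_0-\lambda\one$. We write its operations as $\fn(a_1,\dots,a_k,\nu)$. Such modules form a dg category, in which
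\begin{equation}\label{eq:hom}
\hom_{\cA}(N,N')=\prod_{k\ge0}\Hom_{\Lambda_0}\big(\overline{\cA}[1]^{\otimes k}\otimes N,\,N'\big).
\end{equation}
Here $\overline\cA$ is the quotient by the units, and only composable tensors are taken. A twisted complex $P$ defines the Yoneda module $\cY_P=\cA(-,P)$. We also write $\cY^K=\cA(K,-)$. All these notions make sense over $\Lambda_0/T^\varepsilon$.

\subsection{The mirror functor}
Let $\bL\subset\bK$, and let $A\subset\cA$ be the corresponding full subcategory. Let $\MF_\lambda(A)$ be the category of gapped $A$-modules of curvature $\lambda$ which are free of finite rank over $\Lambda_0$. Its morphism complexes are \eqref{eq:hom}, tensored afterwards with $\Lambda$.

\begin{definition}
The localized mirror functor is
$$\LM:\Fuk_\lambda(\bK)\to\MF_\lambda(A),\qquad \LM(P)=\cY_P|_A=CF(\bL,P).$$
\end{definition}

This is the dg form of the functor of \cite{CHL1,CHL2}. Indeed, take a basis $X_i$ complementary to the units of $A$ and dual noncommuting variables $x_i$, and put $\mathbf b=\sum x_iX_i$. The coefficient of the unit in $\fm(e^{\mathbf b})$ is the potential $W$, and the other coefficients define a derivation of the completed path algebra. The module operations are the Taylor coefficients of the $\mathbf b$-deformed Floer differential. The sum of this operator and the derivation squares to $W-\lambda$. We shall use only the language of modules.

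\begin{definition}
In a $\Lambda_0$-linear triangulated category, $N$ is a $\delta$-retract of $E$ if $T^\delta\id_N$ factors through $E$.
\end{definition}

\section{Floer theory at low energy}\label{sec:low}

Fix a compatible almost complex structure $J_X$ on $X$. In this section we work in $Y=(X\times X,-\omega\oplus\omega)$, with $J=-J_X\oplus J_X$ and background class $\mathrm{pr}_1^*w_2(X)$. Let $\Delta$ be the diagonal and put $m=2n$. We may assume that $X$ is connected.

\subsection{Model Lagrangians}
Put $\theta_j=(j+1)\pi/(m+2)$ for $j=-1,\dots,m$. A tuple $(\Pi_{-1},\dots,\Pi_m)$ of Lagrangian subspaces is \emph{positive} if it can be deformed, through pairwise transverse tuples, to $(e^{i\theta_j}\R^m)_j$ in some linear Darboux coordinates. This is an open condition. By \eqref{eq:deg}, a positive tuple can be graded so that
\begin{equation}\label{eq:pos}
\text{the generator from $\Pi_i$ to $\Pi_j$ has degree }
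\begin{cases}0&\text{if } i<j,\\ m&\text{if } i>j.\end{cases}
\end{equation}
By compactness there is $\eta>0$ such that
\begin{equation}\label{eq:tuple}
(g\Pi,\ g'e^{i\theta_0}\Pi,\ \dots,\ g'e^{i\theta_m}\Pi)
\end{equation}
is positive for every Lagrangian subspace $\Pi\subset\C^m$ and all $g,g'\in U(m)$ at distance at most $\eta$. Fix an integer $\ell\ge\mathrm{diam}\,U(m)/\eta$.

Choose finitely many Darboux charts $\kappa_a$ of $X$, defined on the closed ball of some radius $R$, such that the balls of radius $R/10$ cover $X$. They give Darboux charts $(z,w)\mapsto(\kappa_a(\bar z),\kappa_a(w))$ of $Y$. Fix $\rho>0$ with $(2\ell+4)\sqrt m\,\rho<R/4$. Let $\mathbb T\subset\C^m$ be the product of circles of radius $\rho$. Let $S\subset\C^n$ be a Whitney sphere inside the ball of radius $\rho$, with a base point different from its double point.

The \emph{model Lagrangians} are $\Delta$ and the images under these charts of
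$$v+g\mathbb T\qquad\text{and}\qquad v+(g_1S\times g_2S),$$
where $|v|<R/2$, $g\in U(m)$ and $g_1,g_2\in U(n)$. Those other than $\Delta$ lie in the balls of radius $3R/4$. A \emph{good point} is any point of $\Delta$ or of a model torus, or the base point of a product of spheres. Near a good point a model Lagrangian has one sheet, with uniform bounds on its geometry.

Let $\cC$ be the compact set of positive tuples in $TY$ which consists of the tuples $(e^{\theta_jJ}T_y\Delta)_j$ for $y\in\Delta$, and of the tuples \eqref{eq:tuple} at points of the closed coordinate balls of radius $3R/4$. A tuple $(K,P_0,\dots,P_m)$ of model Lagrangians is \emph{$r$-adapted at $y$} if its members have good points at which the tangent planes are within distance $r$ of a tuple of $\cC$ based at $y$. Distance is measured in the Lagrangian Grassmann bundle. Below, $B(y,\cdot)$ denotes a ball in one of our charts.

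\subsection{Small polygons}

\begin{lemma}\label{lem:local}
For every sufficiently small $\rho_1>0$ there is $\varepsilon>0$ such that:
\begin{enumerate}
\item Non-constant holomorphic spheres, and non-constant holomorphic polygons with boundary on a single model Lagrangian, have area at least $\varepsilon$.
\end{enumerate}
Moreover, for each $\delta\in(0,\varepsilon)$ there is $r>0$ such that the following hold for every tuple which is $r$-adapted at $y$.
\begin{enumerate}
\setcounter{enumi}{1}
\item In $B(y,3\rho_1)$ each member is a disc. Any two of these discs meet in exactly one point, and do so transversely.
\item A stable polygon of area less than $\varepsilon$, with boundary on the tuple and with one of these points as a corner, lies in $B(y,2\rho_1)$.
\item The signed area of a polygon in this ball, with boundary on the tuple and at most $m+2$ corners, depends only on the corners. Its absolute value is less than $\delta$.
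\item For any three members in their cyclic order, the virtual count of triangles in this ball is $\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Spheres have area bounded below, and discs on $\Delta$ unfold to spheres in $X$. Consider a polygon on another model Lagrangian. If it leaves the coordinate ball of radius $R$, its area is bounded below by the monotonicity lemma \cite{Si}. Otherwise its area is an integer multiple of $\pi\rho^2$, or of the action of the double point of $S$. This proves (1).

The angles between the planes of a tuple in $\cC$ are bounded below. For small $\rho_1$ and $r$, each member meets $B(y,3\rho_1)$ in a graph over the corresponding plane, with slope much smaller than these angles. This gives (2), with intersection points at distance $O(r)$ from $y$. It also gives $c\in(0,1/2)$, independent of $r$, such that a ball of radius $c\rho_1$ centered at distance $3\rho_1/2$ from $y$ meets at most one member.

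If a polygon as in (3) leaves $B(y,2\rho_1)$, some non-constant component passes through the center of such a ball. By Stokes' theorem this component is not contained in the ball. Monotonicity, with boundary on one sheet, bounds its area below by a constant times $\rho_1^2$. We take $\varepsilon$ below this bound.

For (4), the Liouville form of the chart has a primitive on each disc. The area is the sum of the increments of these primitives between consecutive corners, so it is $O(r)$.

The triangles in (5) have index zero by \eqref{eq:pos}. They cannot degenerate, since discs and bigons in the ball have area zero. Translate the three discs by $O(r)$ until they pass through a common point. Statements (2)--(4) hold along the way, so the moduli spaces remain compact and the count does not change. At the end the area is zero, and only the constant triangle remains. An element of the kernel of its linearized operator is a holomorphic triangle with boundary on linear Lagrangian subspaces. It has area zero and hence vanishes. So the constant triangle is regular, and the count is $\pm1$.
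\end{proof}

Fix $\rho_1$ much smaller than the injectivity radii of $\Delta$ and of the model tori, and fix $\varepsilon$ accordingly. By (1), the category of a clean collection of model Lagrangians is uncurved modulo $T^\varepsilon$.

\subsection{Approximating one Lagrangian}

\begin{prop}\label{prop:sweep}
Let $K$ be $\Delta$ or a model torus, and let
$$y\mapsto(T_yK,\Pi_0(y),\dots,\Pi_m(y))$$
be a continuous map from $K$ to $\cC$. Let $\mathcal S$ be a set of model Lagrangians, other than $\Delta$, such that each $\Pi_j(y)$ is the tangent plane of some member of $\mathcal S$ at a good point.

For every $\delta\in(0,\varepsilon)$ there are finitely many small generic translates $P_s$ of members of $\mathcal S$ such that, modulo $T^\varepsilon$, $K$ is a $\delta$-retract of a twisted complex $E$. Here $E$ has a filtration with $m+1$ layers, each a direct sum of shifts of the $P_s$.
\end{prop}

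\begin{proof}
Take a fine smooth triangulation of $K$, and let $\mathcal T$ be its barycentric subdivision. A vertex $s$ of $\mathcal T$ is the barycenter of a simplex of some dimension $j(s)$. A simplex of $\mathcal T$ is a chain $\sigma=(s_0<\dots<s_k)$ along which $j$ increases. Choose a member of $\mathcal S$ tangent to $\Pi_{j(s)}(s)$ at a good point, and let $P_s$ be a small generic translate of it. If the triangulation is fine enough, each top simplex gives an $r$-adapted tuple. We obtain local intersection points
$$x_s\in CF(K,P_s),\qquad e_{st}\in CF(P_s,P_t)\ \ (s<t),\qquad x_s^\vee\in CF(P_s,K).$$

Consider the bar complex
$$\bigoplus CF(K,P_{s_0})\otimes CF(P_{s_0},P_{s_1})\otimes\dots\otimes CF(P_{s_k},K).$$
Its differential $\partial$ applies one operation to a proper consecutive subword. Applying an operation to the whole word gives a chain map $\mu$ to $CF(K,K)$. For each simplex put
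$$w_\sigma=x_{s_0}\otimes e_{s_0s_1}\otimes\dots\otimes e_{s_{k-1}s_k}\otimes x_{s_k}^\vee,$$
and let $a(\sigma)$ be the area of a local polygon with these corners.

By Lemma \ref{lem:local}(3), an operation on a proper subword of $w_\sigma$ has as output a multiple of a local intersection point. By \eqref{eq:pos}, only $\fm_2$ has the right degree. So Lemma \ref{lem:local}(5) gives, for $k\ge1$,
\begin{equation}\label{eq:faces}
\partial w_\sigma=\sum_{i=0}^k\pm T^{a(\sigma)-a(\partial_i\sigma)}w_{\partial_i\sigma}.
\end{equation}
The exponents are areas of holomorphic triangles, and $a$ vanishes on vertices. Hence $0\le a(\sigma)<\delta$. Also $\mu(w_\sigma)=T^{a(\sigma)}F(\sigma)$, where $F(\sigma)$ is an $(m-k)$-form on $K$. It is supported within distance $C_1\rho_1$ of the vertex $s_0$, for a uniform constant $C_1$. For a vertex $s$ only the constant polygon contributes, so $\int_KF(s)=\pm1$.

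We now normalize the signs. Change the signs of the $w_s$ so that $\int_KF(s)=1$. Discard the powers of $T$ in \eqref{eq:faces} and argue by induction on $k$. The right side is a reduced cycle supported on the boundary of $\sigma$. For $k=1$ this follows from Stokes' theorem, and for $k>1$ from $\partial^2=0$. Such a cycle is a multiple of the simplicial boundary of $\sigma$. So, after changing the sign of $w_\sigma$, we may assume that \eqref{eq:faces} has the usual simplicial signs.

Thus $F$ is an augmentation-preserving chain map from the simplicial chains of $\mathcal T$ to currents on $K$. So is integration over simplices. Both are carried by the geodesic balls about $s_0$ of radius $(C_1+1+\dim\sigma)\rho_1$, and these balls increase with $\sigma$. Compactly supported currents on a ball form an acyclic augmented complex. By the acyclic carrier theorem the two maps are homotopic. There are no currents of dimension $m+1$, so they agree on the fundamental cycle. Summing over the oriented top simplices, we obtain a cycle
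$$\zeta=\sum_{\dim\sigma=m}\pm T^{\delta-a(\sigma)}w_\sigma\qquad\text{with}\qquad\mu(\zeta)=T^\delta\one_K.$$

Finally we apply the construction of \cite[Appendix A]{Ab}. The twisted complex $E$ has one shifted summand $P_{s_0}$ for each $\sigma$, labelled by the tail $e_{s_0s_1}\otimes\dots\otimes x^\vee_{s_k}$ of $w_\sigma$. Its differential consists of the contractions inside the tail, and of the morphism $e_{s_0s_1}$ which removes the first letter of the tail. It lowers $\dim\sigma$, so there are $m+1$ layers. The cycle $\zeta$ is a closed morphism $K\to E$, the $x_s^\vee$ form a closed morphism $E\to K$, and their composite is $\mu(\zeta)$.
\end{proof}

\section{The reference Lagrangian}\label{sec:ref}

From now on $\delta=\varepsilon/16$.

\subsection{Approximating the diagonal}

\begin{prop}\label{prop:diag}
There are a finite collection $\bL$ of pairwise transverse Whitney spheres in $X$ and a finite set $\cP$ of model Lagrangians $L\times L'$, with $L,L'\in\bL$, such that $\{\Delta\}\cup\cP$ is clean and, modulo $T^\varepsilon$, $\Delta$ is a $\delta$-retract of an iterated cone of shifts of members of $\cP$. In the graded case this holds in the $\Z$-graded category.
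\end{prop}

\begin{proof}
Choose $\delta_0>0$ with $\delta_0\sum_{j=0}^{\ell+1}(m+1)^j<\delta$. We apply Proposition \ref{prop:sweep} with $\delta_0$ in $\ell+2$ rounds.

In the first round we take $K=\Delta$ with the tuples $(e^{\theta_jJ}T_y\Delta)_j$. Every Lagrangian plane at $y$ is tangent to a model torus, so $\Delta$ is approximated by tori $v+g\mathbb T$.

In each of the next $\ell$ rounds we treat every torus $K=v+g\mathbb T$ produced by the previous round. Move $g$ a distance $\eta$ towards $1$ along a shortest geodesic, stopping at $1$, and call the result $g'$. At the point $v+gt$ use the tuple \eqref{eq:tuple} with $\Pi=T_t\mathbb T$. Since $e^{i\theta}\mathbb T=\mathbb T$, its last $m+1$ planes are tangent to translates of $g'\mathbb T$. After these rounds all the tori produced have $g=1$.

In the last round we use \eqref{eq:tuple} with $g=g'=1$. These planes are products of Lagrangian subspaces of $\C^n$. So each is tangent to a product of Whitney spheres at its base point. Let $\cP$ be the resulting set of products, and $\bL$ the set of their factors. The choice of $\rho$ keeps $|v|<R/2$ in every round. By Sard's theorem, generic translations make distinct model Lagrangians transverse in $Y$, and distinct members of $\bL$ transverse in $X$.

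Take the triangulated category generated by all these objects modulo $T^\varepsilon$, and form its Verdier quotient by the subcategory generated by $\cP$. Let $\tau(Q)$ be the infimum of those $a$ for which $T^a\id_Q=0$ in the quotient. On a direct sum $\tau$ is the maximum, and on an exact triangle it is subadditive. So in each application of Proposition \ref{prop:sweep},
$$\tau(K)\le\delta_0+(m+1)\max_s\tau(P_s).$$
Hence $\tau(\Delta)<\delta$. A morphism which vanishes in a Verdier quotient factors through the subcategory. This gives $\Delta\xrightarrow{i}E\xrightarrow{p}\Delta$ with composite $T^\delta$. The conclusion involves only $\{\Delta\}\cup\cP$, and is invariant under homotopy equivalence.

In the graded case, $\Delta$ and the Whitney spheres can be graded, but the tori cannot. So $E$ is at first only $\Z/2$-graded. Pass to a minimal model of $\{\Delta\}\cup\cP$, and let $b$ be the matrix of $E$. Contracting matrix indices in $\sum i\otimes b\otimes\dots\otimes b\otimes p$ gives a cycle in the bar complex whose image under $\mu$ is cohomologous to $T^\delta\one$. This bar complex is $\Z$-graded, and the degree zero component of the cycle has the same property. The construction at the end of the previous proof, applied to all tails of bounded length, gives a graded factorization.
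\end{proof}

Fix $\bL$, and fix a minimal model $A$ for it. For a clean collection $\bK\supset\bL$, let $\cA$ be a minimal model of $\bK$. By Theorem \ref{thm:F1}(2), its full subcategory on $\bL$ is isomorphic to $A$. Extend this isomorphism by the identity on the other morphism spaces, and transport the operations. Then $A$ is literally a full subcategory of $\cA$. By Lemma \ref{lem:local}(1), the objects of $\bL$ are uncurved modulo $T^\varepsilon$.

\subsection{From correspondences to bimodules}

\begin{theorem}[{\cite[\S\S5, 6, 16]{Fu}}]\label{thm:F2}
Counting quilted strips defines a gapped unital $A_\infty$ tri-module $M(K;Q;K')$ for $K,K'\in\bK$ and $Q\in\{\Delta\}\cup\cP$. Its underlying module is the completed de Rham complex of $\widetilde K\times_X\widetilde Q\times_X\widetilde K'$. Modulo $\Lambda_+$ its differential is $\pm d$, and the following hold up to sign, for the natural relative spin structures on $\Delta$ and $L\times L'$.
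\begin{enumerate}
\item Let $u_K\in M(K;\Delta;K)$ be the function $1$ on the diagonal component. Then $x\mapsto\fn(x,u_{K'})$ and $x\mapsto\fn(u_K,x)$ are the identification $CF(K,K')=M(K;\Delta;K')$.
\item Let $u\in M(L;L\times L';L')$ be the function $1$ on the diagonal component. Then $x\otimes y\mapsto\fn(x,\fn(u,y))$ is the exterior product
$$CF(K,L)\otimes CF(L',K')\to M(K;L\times L';K').$$
\end{enumerate}
\end{theorem}

Assertions (1) and (2) record the contribution of constant strips, as in the verification in \cite{Fu} that $1$ is a cyclic element. These strips are regular, since they unfold to constant triangles with two sides on the same sheet. The construction in \cite{Fu} uses a modified compactification of sphere bubbles in $Y$. This does not affect Proposition \ref{prop:diag}, since no spheres occur below energy $\varepsilon$.

\begin{prop}\label{prop:bimod}
Modulo $T^\varepsilon$, the diagonal bimodule of $\cA$ is a $\delta$-retract of an iterated cone of shifts of bimodules $\cY_L\otimes\cY^{L'}$ with $L,L'\in\bL$.
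\end{prop}

\begin{proof}
We work modulo $T^\varepsilon$, and pull the tri-module back to $\cA$ on both sides. The objects $Q$ are uncurved, so $Q\mapsto M(-;Q;-)$ is a contravariant $A_\infty$-functor $\Phi$ to $\cA$-bimodules. The elements $u$, and $u_L$ for $L\in\bL$, are closed. Indeed the strips contributing to their differentials are polygons on $L\times L'$ or on $L$, so Lemma \ref{lem:local}(1) applies.

By Theorem \ref{thm:F2}(1) and Lemma \ref{lem:cyclic}, we may pull back on the left by an automorphism of $\cA$ so that $\Phi(\Delta)$ becomes homotopy equivalent to the diagonal. This automorphism has no constant term at the objects of $\bL$, so $u$ remains closed. Hence
$$(a_1,\dots,a_k,\ x\otimes y,\ c_1,\dots,c_l)\mapsto\sum_{j}\fn\big(a_1,\dots,a_k,x,\fn(u,y,c_1,\dots,c_j),c_{j+1},\dots,c_l\big)$$
is a closed morphism $\cY_L\otimes\cY^{L'}\to\Phi(L\times L')$. By Theorem \ref{thm:F2}(2) and the K\"unneth formula it is a quasi-isomorphism modulo $\Lambda_+$. By Lemma \ref{lem:equiv} it is a homotopy equivalence. Now apply $\Phi$ to Proposition \ref{prop:diag}.
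\end{proof}

Note that $\varepsilon$ and $\delta$ do not depend on $\bK$, although members of $\bK$ may bound discs of arbitrarily small area.

\section{Lifting to the Novikov field}\label{sec:lift}

\begin{lemma}\label{lem:approx}
Let $N$ be a gapped $\cA$-module of curvature $\lambda\in\Lambda_+$ which is free of finite rank. Modulo $T^\varepsilon$, it is a $\delta$-retract of $\cY_{P}$ for a twisted complex $P$ on $\bL$ with $\bar b$ strictly upper triangular. The size of $P$ is at most $C\cdot\mathrm{rank}\,N$, where $C$ depends only on $\cA$.
\end{lemma}

\begin{proof}
Apply the bar tensor product $-\otimes_\cA N$ to Proposition \ref{prop:bimod}. The module operations define closed morphisms
$$\cA\otimes_\cA N\to N,\qquad(\cY_L\otimes\cY^{L'})\otimes_\cA N\to\cY_L\otimes N(L').$$
Modulo $\Lambda_+$ these are the usual bar resolutions. So they are homotopy equivalences by Lemma \ref{lem:equiv}. The module $\cY_L\otimes N(L')$ is the Yoneda module of the twisted complex $L\otimes N(L')$, whose matrix is the differential of $N(L')$ times the unit. It has $\bar b=0$. By Lemma \ref{lem:yoneda}, an iterated cone of such modules is homotopy equivalent to the Yoneda module of an iterated cone of these twisted complexes.
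\end{proof}

\begin{prop}\label{prop:ff}
For $\lambda\in\Lambda_+$, the functor $\LM$ is cohomologically fully faithful.
\end{prop}

\begin{proof}
Let $Q,Q'$ be twisted complexes on $\bK$. For a module $N$, let $G(N)$ be the cone of the restriction map
$$\hom_\cA(N,\cY_{Q'})\to\hom_A(N|_A,\cY_{Q'}|_A).$$
By Lemma \ref{lem:yoneda}, it suffices to show that $T^\delta$ kills the cohomology of $G(\cY_Q)$. The same lemma shows that $G(\cY_P)$ is acyclic for every twisted complex $P$ on $\bL$ over $\Lambda_0/T^\varepsilon$. So by Lemma \ref{lem:approx}, $T^\delta$ kills the cohomology of $G(\cY_Q)/T^\varepsilon$.

The complex $G(\cY_Q)$ is complete and torsion-free. Given a cocycle $y_0$, write $T^\delta y_0=dv_0+T^\varepsilon y_1$. Then $y_1$ is a cocycle, and we can repeat. This gives $T^\delta y_0=d\sum_kT^{k(\varepsilon-\delta)}v_k$.
\end{proof}

Call a twisted complex \emph{tame} if $\bar b$ is strictly upper triangular modulo $T^{\varepsilon/2}$. The point of the next result is that the size and the exponent $\varepsilon/2$ are both uniform.

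\begin{prop}\label{prop:size}
There is a constant $C_A$ with the following property. For every $\lambda\in\Lambda_+$ and $N\in\MF_\lambda(A)$ there is a tame twisted complex $P$ on $\bL$, of size at most $C_A\cdot\mathrm{rank}\,N$, such that $\cY_P\cong N\oplus N[1]$ in $H^0\MF_\lambda(A)$.
\end{prop}

\begin{proof}
\emph{Step 1: approximation modulo $T^\varepsilon$.} Lemma \ref{lem:approx} with $\cA=A$ gives morphisms $i:N\to\cY_{P'}$ and $p:\cY_{P'}\to N$ with $pi=T^\delta$ in the homotopy category. Put $g=T^\delta-ip$, so that $pg=0$ and $gi=0$. By Lemma \ref{lem:yoneda}, $\Cone(g)\simeq\cY_{P_0}$ for a twisted complex $P_0$ of twice the size of $P'$, with $\bar b_0$ strictly upper triangular.

Put $N'=N\oplus N[1]$. Define $f:\cY_{P_0}\to N'$ as follows. Its first component is an extension of $p$ to the cone. Its second component is the boundary map followed by $p[1]$.

Let $H=\Hom^*(Q,-)$ for any module $Q$. Then $H(f)$ maps the exact sequence
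$$0\to\mathrm{coker}\,H(g)\to H(\cY_{P_0})\to\ker H(g)[1]\to0$$
to the split sequence for $H(N')$, and both outer maps are induced by $p$. Since $pi=T^\delta$ and $T^\delta=g+ip$, the kernels and cokernels of the outer maps are killed by $T^\delta$. So those of $H(f)$ are killed by $T^{2\delta}$, and $H(\Cone f)$ is killed by $T^{4\delta}$. Taking $Q=\Cone f$, we see that $T^{\varepsilon/4}$ is null-homotopic on $\Cone f$.

\emph{Step 2: correction.} By Lemma \ref{lem:yoneda} we may assume that $f=\iota(\nu_0)$ for a closed element $\nu_0\in N'(P_0)$. Lift $b_0$ and $\nu_0$ to $\Lambda_0$, keeping their degrees and the triangular form of $\bar b_0$. We want to solve
$$\mathcal E(b,\nu):=\big(\fm(e^b)-\lambda\one,\ \fn(e^b,\nu)\big)=0.$$
The linearization of $\mathcal E$ is
$$D_{b,\nu}(x,y)=\big(\fm(e^b,x,e^b),\ \fn(e^b,x,e^b,\nu)+\fn(e^b,y)\big),$$
and the $A_\infty$ relations give $D_{b,\nu}\,\mathcal E(b,\nu)=0$. Modulo $T^\varepsilon$, the operator $D_0=D_{b_0,\nu_0}$ is the differential of the complex $(\Cone f)(P_0)$. So there is an operator $h$ with $D_0h+hD_0\equiv T^{\varepsilon/4}$ modulo $T^\varepsilon$.

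Suppose that $(b,\nu)\equiv(b_0,\nu_0)$ modulo $T^{3\varepsilon/4}$, and that $\mathcal E(b,\nu)=T^ay$ with $a\ge\varepsilon$. This holds initially. Then $D_{b,\nu}y=0$. Hence $D_0y\equiv0$ and $D_{b,\nu}hy\equiv T^{\varepsilon/4}y$ modulo $T^{3\varepsilon/4}$. Subtract $T^{a-\varepsilon/4}hy$ from $(b,\nu)$. This correction is divisible by $T^{3\varepsilon/4}$. Its linear contribution cancels $T^ay$ modulo $T^{a+\varepsilon/2}$, and its higher order contributions are divisible by $T^{2a-\varepsilon/2}$. So the new value of $\mathcal E$ is divisible by $T^{a+\varepsilon/2}$.

The iteration converges to a tame twisted complex $P$ and a closed morphism $\tilde f=\iota(\nu):\cY_P\to N'$. Modulo $T^{3\varepsilon/4}$ they agree with $P_0$ and $f$.

\emph{Step 3: invertibility.} Lift the null-homotopy of Step 1 to an endomorphism $\tilde h$ of $\Cone\tilde f$. Then $d\tilde h=T^{\varepsilon/4}(\id+T^{\varepsilon/2}k)$ for some $k$. The factor in parentheses is closed, and it is invertible by the geometric series. So $\Cone\tilde f$ is contractible after tensoring with $\Lambda$.
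\end{proof}

\section{Boundedness}\label{sec:bounded}

\subsection{Volume and rank}

\begin{lemma}[cf.\ \cite{CGG}]\label{lem:crofton}
There is a constant $C_\bL$ such that every closed Lagrangian submanifold $K$ is Hamiltonian isotopic to one which meets $\bL$ transversely in at most $C_\bL\vol(K)$ points.
\end{lemma}

\begin{proof}
Choose functions $h_1,\dots,h_q$ whose differentials span $T^*X$ everywhere. Let $\psi_t$ be the time-one flow of $\sum t_ih_i$, and let $\widetilde\bL$ be the disjoint union of the spheres. For a small closed ball $B\subset\R^q$, the map $\Psi:B\times\widetilde\bL\to X$, $(t,x)\mapsto\psi_t(x)$, is a submersion. By the coarea formula, the $q$-manifold $\Psi^{-1}(K)$ has volume at most $C\vol(K)$, with $C$ independent of $K$. Its fiber over $t\in B$ is the intersection of $\psi_t^{-1}(K)$ with $\bL$. So the integral over $B$ of the number of intersection points is at most $C\vol(K)$. Almost every $t$ gives a transverse intersection.
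\end{proof}

Given finitely many branes, we apply this to each of them and then perturb slightly. Together with $\bL$ they form a clean collection, and $\mathrm{rank}\,\LM(K)$ is bounded by $C_\bL$ times the original volume of $K$.

\subsection{Affinoid families}
A \emph{type} $\tau$ is a list $L_1[d_1],\dots,L_s[d_s]$ of shifted objects of $\bL$. Expand a matrix $b$ of degree one in a homogeneous basis of $A$ which contains the units. Tameness says that the non-unit coefficients of $b_{ij}$ for $i\ge j$ lie in $T^{\varepsilon/2}\Lambda_0$. All other coefficients lie in $\Lambda_0$. So these coefficients, together with $\lambda$ in the $\Z/2$-graded case, range over a closed polydisc.

For $k\ge3$, the coefficients of $\fm_k(b,\dots,b)$ have valuation at least $\lfloor k/s\rfloor\varepsilon/2$ on this polydisc. Hence $\fm(e^b)$ converges in its Tate algebra. The equation $\fm(e^b)=\lambda\one$ defines an affinoid space $Z_\tau$, whose points are the tame twisted complexes $P_z$ of type $\tau$. Its algebra $\cO_\tau$ is Noetherian, and its ideals are closed \cite[\S6.1]{BGR}. For the same reason the deformed operations converge. So the universal twisted complex $P$ has an endomorphism $A_\infty$-algebra which is finite free over $\cO_\tau$.

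\begin{proof}[Proof of Theorem \ref{thm:bounded}]
By Lemma \ref{lem:crofton} and Propositions \ref{prop:ff} and \ref{prop:size}, after a Hamiltonian isotopy $K\oplus K[1]$ is isomorphic to a tame twisted complex of size at most $C_AC_\bL V$. In the $\Z/2$-graded case there are finitely many types of this size. Take for $Z$ the disjoint union of the corresponding $Z_\tau$.

In the graded case we must also bound the shifts $d_i$. Since $A$ has finite rank, $b_{ij}=0$ when $|d_i-d_j|$ exceeds a fixed constant. So the twisted complex is a direct sum of tame blocks, in each of which the $d_i$ lie in an interval of length bounded in terms of $V$. As $K$ is connected and embedded, $HF^0(K,K)=\Lambda$. By the Krull-Schmidt theorem in the idempotent completion, some block is isomorphic to $K$, to $K[1]$, or to $K\oplus K[1]$. In the first two cases add to the block its own shift by one. After an overall shift only finitely many types remain.
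\end{proof}

\subsection{Rigid objects}

\begin{prop}\label{prop:finite}
Fix a type $\tau$. Up to isomorphism, only finitely many non-zero modules $N$ satisfy $\Hom^1(N,N)=0$ over $\Lambda$ and $N\oplus N[1]\cong\cY_{P_z}$ for some $z\in Z_\tau$.
\end{prop}

\begin{proof}
Each $P_z$ has a finite-dimensional endomorphism algebra, and hence finitely many summands up to isomorphism. So if the statement fails, there are points $z_1,z_2,\dots$ with $\cY_{P_{z_i}}\cong N_i\oplus N_i[1]$ as above, such that the $P_{z_i}$ are pairwise non-isomorphic.

Take an irreducible component of the Zariski closure of these points which contains infinitely many of them, and discard the other points. Let $\cO$ be its reduced coordinate ring. Then $\cO$ is a Noetherian domain, and every non-zero element of $\cO$ is non-zero at infinitely many $z_i$. After renumbering, the differential of $\End(P)\otimes\cO$ has its generic rank at $z_1$. Let $I$ be the maximal ideal of $z_1$, and $\widehat\cO$ the completion at $I$. By the choice of $z_1$, the complex $\End(P)\otimes\widehat\cO$ is the sum of a contractible complex and a free complex with zero differential.

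Put $P_1=P_{z_1}$ and $B=\End(P_1)\otimes\Lambda$. Write the universal matrix as $b(z_1)+\beta$. Then $\beta\in I\widehat\cO\otimes B^1$ solves the Maurer-Cartan equation of $B$, with right side $(\lambda-\lambda(z_1))\one$. Choose a strictly unital $A_\infty$ quasi-isomorphism from $B$ to its minimal model $H=H^*(B)$. It takes $\beta$ to a solution $\gamma\in I\widehat\cO\otimes H^1$ of the same equation in $H$. It also gives homotopy equivalences
\begin{equation}\label{eq:min}
\begin{aligned}
\End(P)\otimes\widehat\cO&\simeq(H\otimes\widehat\cO,\ \fm_1^{\gamma,\gamma}),\\
\hom(P_1,P)\otimes\widehat\cO&\simeq(H\otimes\widehat\cO,\ \fm_1^{0,\gamma}),
\end{aligned}
\end{equation}
since these are maps of finite free complexes which are quasi-isomorphisms modulo $I$.

The differential $\fm_1^{\gamma,\gamma}$ vanishes modulo $I$. Homotopy equivalent finite free complexes with this property are isomorphic. Therefore $\fm_1^{\gamma,\gamma}=0$.

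We claim that $\gamma=0$. Otherwise let $\kappa\in(I^k/I^{k+1})\otimes H^1$ be its non-zero leading term. Modulo $I^{k+1}$, the operator $\fm_1^{\gamma,\gamma}$ is the commutator with $\kappa$. So $\kappa$ commutes with the projection of $N_1\oplus N_1[1]$ onto $N_1$. Its components therefore lie in
$$\Hom^1(N_1,N_1)\oplus\Hom^1(N_1[1],N_1[1])=0,$$
which is a contradiction.

It follows that $\lambda=\lambda(z_1)$ in $\widehat\cO$, and hence in $\cO$. By \eqref{eq:min}, the identity class of $P_1$ lifts to a cocycle in $\hom(P_1,P)\otimes\widehat\cO$. Since $\widehat\cO$ is flat over $\cO$, there is a cocycle $f$ over $\cO$ with the same value at $z_1$. Now $f(z)$ is an isomorphism exactly when the endomorphism complex of its cone is acyclic. This is a Zariski open condition on a finite free complex, and it holds at $z_1$. So $P_{z_i}\cong P_1$ for infinitely many $i$, a contradiction.
\end{proof}

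\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $N(V)$ be the total number of modules counted by Proposition \ref{prop:finite}, over the finitely many types which occur in $Z$. It depends on $A$ and $V$, but not on $\bK$. Given $N(V)+1$ rigid branes of volume at most $V$, perturb them into a clean collection as after Lemma \ref{lem:crofton}. Two of them have isomorphic images under $\LM$, up to shift. They are isomorphic up to shift by Proposition \ref{prop:ff}.
\end{proof}

\section{Application to special Lagrangians}

We now consider the graded case. The degree of an intersection point depends only on the homotopy class of the pair formed by $\Omega$ and its almost complex structure. So this almost complex structure need not be $J_X$.

The following lemma is the uniqueness principle of Thomas-Yau \cite{TY}; see also \cite{IJO,AI,Li}. We include a proof since we do not assume real analyticity.

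\begin{lemma}\label{lem:TY}
Let $K$ and $K'$ be graded branes on distinct special Lagrangians, with constant phases $\theta\ge\theta'$. Then $HF^0(K,K')=0$.
\end{lemma}

\begin{proof}
It suffices to move $K$ by a Hamiltonian isotopy so that its phase exceeds $\theta'$ at every point of intersection with $K'$. This condition survives a further small perturbation which makes the intersection transverse. Then all generators have positive degree by \eqref{eq:deg}.

If $\theta>\theta'$ there is nothing to do, so let $\theta=\theta'$. Since both Lagrangians are closed and connected, $K\cap K'$ is a proper closed subset of $K$. Let $U\neq K$ be a compact neighborhood of it in $K$. Take a Morse function $f$ on $K$, and move its critical points out of $U$ by a diffeomorphism.

The Hamiltonian flow of an extension of a function $h$ on $K$ moves $K$ with normal velocity $\pm J\nabla h$. Differentiating $\arg\Omega$ on a tangent frame, we find that the first variation of the phase is
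$$\pm\,\mathrm{div}\nabla h+\xi(h),$$
where $\xi$ is a vector field on $K$ independent of $h$. For $h=\pm e^{cf}$, with the matching sign, this equals $e^{cf}(c^2|\nabla f|^2+O(c))$. It is positive on $U$ when $c$ is large. So after a short time the phase exceeds $\theta'$ on the image of $U$, and the image of $K\setminus U$ is still disjoint from $K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slag}]
A shift of a special Lagrangian brane again has constant phase. An isomorphism of non-zero objects gives non-zero classes in $HF^0$ in both directions. So by Lemma \ref{lem:TY}, branes on distinct special Lagrangians are never isomorphic up to shift. By Theorem \ref{thm:rigid}, at most $N(V)$ special Lagrangians of volume at most $V$ underlie a rigid brane.

Suppose $K$ is spin with $b_1=b_2=0$. In the minimal model $\fm_0$ lies in $H^2(K)\otimes\Lambda_+=0$, so $b=0$ is a bounding cochain. Moreover $HF^0(K,K)=\Lambda$, and $HF^1(K,K)$ is a subquotient of $H^1(K)\otimes\Lambda=0$. So $K$ underlies a rigid brane. An oriented $3$-manifold is spin and has $b_2=b_1$, so this covers rational homology spheres in threefolds.

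Finally $|\int_K\Omega|\ge c\,\vol(K)$ for every connected special Lagrangian, where $c>0$ depends only on $\Omega$ and the metric. If $d\Omega=0$, the left side depends only on the homology class of $K$.
\end{proof}

The bound $N(V)$ depends only on $\omega$, on the metric used to measure volume, and on the homotopy class of the grading. So for fixed $\omega$, the number of special Lagrangian rational homology spheres in a given class of a threefold stays bounded as the Calabi-Yau structure varies in a compact family.

\appendix
\section{Algebraic lemmas}

Throughout, $\cA$ is a minimal model as in Section \ref{sec:tw}. The \emph{leading term} of a morphism of modules or bimodules is its component with no inputs from $\cA$.

\begin{lemma}\label{lem:equiv}
Over $\Lambda_0/T^\varepsilon$, let $f$ be a closed gapped morphism of gapped modules of curvature $\lambda\in\Lambda_+$, or of gapped bimodules. If its leading term is a quasi-isomorphism modulo $\Lambda_+$, then $f$ is a homotopy equivalence.
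\end{lemma}

\begin{proof}
Choose a $\C$-linear contraction $h$ of the underlying complex of $\Cone f$ modulo $\Lambda_+$. Regard it as an endomorphism of $\Cone f$ with only a leading term. The leading term of $dh$ is the identity plus a map divisible by a positive power of $T$, so it is invertible. By induction on the number of inputs, $dh$ is invertible. Then $h\circ(dh)^{-1}$ is a contraction.
\end{proof}

For a twisted complex $P$ with summands $K_i[d_i]$ and a module $N$ of the same curvature, let $N(P)=\bigoplus_iN(K_i)[-d_i]$, with differential $\nu\mapsto\fn(e^b,\nu)$. The next lemma is the Yoneda lemma, with the proof of \cite[\S(2g)]{Se}.

\begin{lemma}\label{lem:yoneda}
Over $\Lambda_0$ or $\Lambda_0/T^\varepsilon$, the map
$$\iota:N(P)\to\hom_\cA(\cY_P,N),\qquad\iota(\nu)(a_1,\dots,a_k,x)=\fn(a_1,\dots,a_k,x,e^b,\nu),$$
is a homotopy equivalence.
\end{lemma}

\begin{proof}
Put $\pi(\psi)=\psi(e^b,\one_P)$ and
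$$(h\psi)(a_1,\dots,a_k,x)=\psi(a_1,\dots,a_k,x,e^b,\one_P).$$
These sums converge, since they depend only on $\bar b$. Strict unitality gives $\pi\iota=\id$. Now expand $(d\psi)(a_1,\dots,a_k,x,e^b,\one_P)$. The terms which insert $\fm(e^b)-\lambda\one$ vanish, and so do those containing $\fm(e^b,\one_P,e^b)$. The term containing $\fm_2(x,\one_P)$ is $\psi$, and the terms in which $\psi$ does not receive $x$ give $\iota\pi\psi$. The remaining terms give $d(h\psi)$. Hence $h$ is a homotopy between $\id$ and $\iota\pi$.
\end{proof}

The last lemma is a bimodule version of Fukaya's lemma on cyclic elements \cite[\S6]{Fu}.

\begin{lemma}\label{lem:cyclic}
Over $\Lambda_0/T^\varepsilon$, let $B$ be a gapped unital bimodule with elements $u_K\in B(K,K)$ of degree zero. Suppose that, modulo $\Lambda_+$, these elements are closed, and that $x\mapsto\fn(x,u)$ and $x\mapsto\fn(u,x)$ are quasi-isomorphisms $\cA(K,K')\to B(K,K')$.

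Then there is a gapped strictly unital automorphism $\phi$ of $\cA$, fixing the objects, such that the left pullback $\phi^*B$ is homotopy equivalent to the diagonal. If $K$ is uncurved and $u_K$ is closed, then the constant term of $\phi$ at $K$ is zero.
\end{lemma}

\begin{proof}
By the perturbation lemma \cite[\S5.4]{FOOO}, we may assume that the differential of $B$ vanishes modulo $\Lambda_+$. Then both multiplication maps are isomorphisms. For a word $\mathbf a$, sums below run over its decompositions into consecutive, possibly empty, subwords. Let $\hat\phi$ be the coalgebra map with components $\phi_k$, $k\ge0$, and let $\hat\fm$ be the bar differential. Consider the equations
\begin{equation}\label{eq:cyc}
\sum\fn(\hat\phi(\mathbf a'),u,\mathbf a'')=0\qquad\text{for all words }\mathbf a.
\end{equation}
For a word of length $k$, one term is $\fn(\phi_k(\mathbf a),u)$. Every other term involving $\phi_k$ has an additional factor $\phi_0$. So, by induction on length and energy, there is a unique solution with $\phi_0\equiv0$ mod $\Lambda_+$. By uniqueness it is strictly unital, and it has the stated constant terms. It is invertible since $\phi_1$ is invertible modulo $\Lambda_+$.

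Let $\Theta=\fm\circ\hat\phi-\phi\circ\hat\fm$. Apply the bimodule relation to $\sum\hat\phi(\mathbf a')\otimes u\otimes\mathbf a''$. The terms whose inner operation contains $u$ vanish by \eqref{eq:cyc}. Subtracting \eqref{eq:cyc} for $\hat\fm(\mathbf a)$, we obtain
$$\sum\fn\big(\hat\phi(\mathbf a^{(1)}),\Theta(\mathbf a^{(2)}),\hat\phi(\mathbf a^{(3)}),u,\mathbf a^{(4)}\big)=0.$$
The same induction gives $\Theta=0$. So $\phi$ is an $A_\infty$-automorphism.

Finally put
$$\psi(\mathbf a,x,\mathbf c)=\sum\fn(\hat\phi(\mathbf a'),u,\mathbf a'',x,\mathbf c).$$
In the bimodule relation for these inputs, the terms whose inner operation contains $u$ but not $x$ vanish by \eqref{eq:cyc}. The remaining terms say that $\psi:\cA\to\phi^*B$ is closed. Its leading term is invertible, so it is an isomorphism.
\end{proof}

\end{document}
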